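\documentclass[preprint,3p,12pt,authoryear]{elsarticle}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{tikz}
\usepackage{framed}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}

\newcommand{\turing}{\mathrm{T}}
\newcommand{\Rt}{\mathcal{R}_{\turing}}
\newcommand{\leqt}{\leq_{\turing}}
\newcommand{\nleqt}{\nleq_{\turing}}
\newcommand{\bm}[1]{\mathbf{#1}}
\newcommand{\rest}{\mathord{\restriction}}

\begin{document}

\begin{frontmatter}

\title{A natural definition of the low$_2$\\ recursively enumerable Turing degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
    The low$_2$ degrees are definable in the recursively enumerable (r.e.) Turing degrees, but the known definitions pass through an interpretation of arithmetic. Shore asked for natural, order-theoretic definitions of the jump classes. We give one for low$_2$. An r.e.\ degree $\bm{a}$ is low$_2$ if and only if there are r.e.\ degrees $\bm{z}_0,\bm{z}_1$ with incomplete join, neither of which bounds the lattice $M_3$, such that every r.e.\ degree below $\bm{a}$ is the join of a degree below $\bm{z}_0$ and a degree below $\bm{z}_1$. A variant of this condition is $\Sigma_3$ in the language of partial orders. The main step shows that no uniformly r.e.\ sequence of incomplete sets represents all r.e.\ degrees below a non-low$_2$ degree. We prove this by stacking followers in ``\emph{layers}'' and counting the permissions needed to peel them, as is done when measuring the ``\emph{fickleness}'' that a lattice demands.
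\end{abstract}

\begin{keyword}
    recursively enumerable \sep Turing degrees \sep low$_2$ \sep natural definability \sep fickleness \sep lattice \sep permitting

    \MSC 03D25 \sep 03D55
\end{keyword}

\end{frontmatter}

\section{Introduction}
An old problem about the recursively enumerable (r.e.) Turing degrees $\langle\Rt,\leqt\rangle$ is to recognize the jump classes from the ordering alone. Here a degree $\bm{a}$ is \emph{low$_n$} if $\bm{a}^{(n)}=\bm{0}^{(n)}$, and \emph{high$_n$} if $\bm{a}^{(n)}=\bm{0}^{(n+1)}$. \citet{nss1998} proved that low$_{n+1}$ and high$_n$ are definable in $\Rt$ for all $n\geq1$. Their formulas code models of arithmetic into the degrees and compute double jumps inside those models. \citet{shore2000} asked for \emph{natural} definitions of the jump classes, which should describe how a degree sits in the ordering without such coding. Naturalness has no formal criterion, but there are accepted examples. The contiguous degrees are the locally distributive ones \citep{dl1997}, and the totally $\omega$-c.a.\ degrees are those that bound no critical triple \citep{dgw2007}. As far as we know, no definition of this kind has been found for a nontrivial jump class. We give one for low$_2$.

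Several earlier results come close. \citet{ss1990,ss1993} found a configuration, the Slaman triple, that occurs below every high degree and below no low$_2$ degree. It does not define low$_2$, since some high$_2$ degree also bounds no such triple \citep{leonhardi1996}. \citet{ds1995} showed that the low$_2$ degrees are those below an incomplete degree that has a greatest r.e.\ truth-table degree. This characterization is exact, but it refers to a second reducibility. \citet{ds1996} embedded the lattice $M_3$ (Figure~\ref{fig:pair}) below every non-low$_2$ degree. However, the ability to bound $M_3$ is decided by ``\emph{fickleness}'', which measures by an ordinal how often the functions below a degree change their minds \citep{dg2020,ko2021}. Low degrees can be fickle enough to bound $M_3$ \citep{dg2020,ko2019}, so this test does not define low$_2$ either.

We apply the $M_3$ test to two auxiliary degrees, and compare $\bm{a}$ with them. From now on all degrees are r.e., and $\cup$ denotes their join.

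\begin{Definition} \label{def:distribute}
    Let $\bm{y},\bm{z},\bm{z}_0,\bm{z}_1\in\Rt$.
    \begin{enumerate}
        \item $\bm{z}$ is \emph{$M_3$-free} if there is no lattice embedding of $M_3$ into $\Rt$ below $\bm{z}$. Embeddings need not preserve $\bm{0}$.
        \item $(\bm{z}_0,\bm{z}_1)$ is a \emph{small pair} if $\bm{z}_0$ and $\bm{z}_1$ are $M_3$-free and $\bm{z}_0\cup\bm{z}_1<\bm{0}'$.
        \item $\bm{y}$ \emph{distributes over} $(\bm{z}_0,\bm{z}_1)$ if $\bm{y}=\bm{y}_0\cup\bm{y}_1$ for some $\bm{y}_0\leq\bm{z}_0$ and $\bm{y}_1\leq\bm{z}_1$.
    \end{enumerate}
\end{Definition}

\begin{figure}[tpb]
    \centering
    \begin{tikzpicture}[thick,pt/.style={circle,fill=black,inner sep=1.2pt}]
        \node[pt] (p) at (0,-1) {};
        \node[pt] (x0) at (-1,0) {};
        \node[pt] (x1) at (0,0) {};
        \node[pt] (x2) at (1,0) {};
        \node[pt] (q) at (0,1) {};
        \draw (p)--(x0)--(q)--(x2)--(p)--(x1)--(q);
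        \node at (0,-1.5) {$M_3$};
        \node[pt,label=left:{$\bm{z}_0$}] (z0) at (4,0.3) {};
        \node[pt,label=right:{$\bm{z}_1$}] (z1) at (7,0.3) {};
        \node[pt,label=above:{$\bm{z}_0\cup\bm{z}_1<\bm{0}'$}] (t) at (5.5,1.2) {};
        \node[pt,label=right:{$\bm{y}$}] (y) at (5.5,0) {};
        \node[pt,label=below:{$\bm{y}_0$}] (y0) at (4.5,-1) {};
        \node[pt,label=below:{$\bm{y}_1$}] (y1) at (6.5,-1) {};
        \draw (y0)--(z0)--(t)--(z1)--(y1)--(y)--(y0) (y)--(t);
    \end{tikzpicture}
    \caption{A degree $\bm{a}$ is low$_2$ exactly when one pair of $M_3$-free degrees completes the diagram on the right for every $\bm{y}\leq\bm{a}$.}
    \label{fig:pair}
\end{figure}

\begin{Theorem} \label{thm:main}
    The following are equivalent for $\bm{a}\in\Rt$.
    \begin{enumerate}
        \item[(1)] $\bm{a}$ is low$_2$.
        \item[(2)] There is a small pair over which every $\bm{y}\leq\bm{a}$ distributes.
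        \item[(3)] There is a small pair $(\bm{z}_0,\bm{z}_1)$ such that every $\bm{y}\leq\bm{a}$ is the least upper bound of $\{\bm{u}\leq\bm{y}:\bm{u}\leq\bm{z}_0\text{ or }\bm{u}\leq\bm{z}_1\}$.
        \item[(4)] There is a uniformly r.e.\ sequence of incomplete sets whose degrees include every $\bm{y}\leq\bm{a}$.
    \end{enumerate}
\end{Theorem}

Conditions (2) and (3) mention only the ordering, and (3) needs few quantifiers:

\begin{Corollary} \label{cor:sigma3}
    The low$_2$ degrees are defined in $\langle\Rt,\leqt\rangle$ by a $\Sigma_3$ formula without parameters.
\end{Corollary}
\begin{proof}
    A degree $\bm{z}$ bounds $M_3$ if and only if there are pairwise incomparable $\bm{x}_0,\bm{x}_1,\bm{x}_2$, and $\bm{p},\bm{q}$ with $\bm{p}\leq\bm{x}_i\leq\bm{q}\leq\bm{z}$ for all $i$, such that for all $\bm{v}$ and all $i\neq j$,
    \[(\bm{v}\leq\bm{x}_i,\bm{x}_j\implies\bm{v}\leq\bm{p})\quad\text{and}\quad(\bm{x}_i,\bm{x}_j\leq\bm{v}\implies\bm{q}\leq\bm{v}).\]
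    So being $M_3$-free is $\Pi_2$. Condition (3) says that there are $\bm{z}_0,\bm{z}_1,\bm{b},\bm{c}$ such that $\bm{z}_0,\bm{z}_1\leq\bm{b}$, $\bm{c}\nleq\bm{b}$, both $\bm{z}_i$ are $M_3$-free, and
    \[(\forall\bm{y},\bm{v})\,\big[\bm{y}\leq\bm{a}\ \&\ \bm{y}\nleq\bm{v}\implies(\exists\bm{u})\,[\bm{u}\leq\bm{y}\ \&\ \bm{u}\nleq\bm{v}\ \&\ (\bm{u}\leq\bm{z}_0\text{ or }\bm{u}\leq\bm{z}_1)]\big].\qedhere\]
\end{proof}

Our method comes from the analysis of lattice embeddings by \citet{ko2021}, which builds on \citet{dgw2007} and \citet{dg2020}. There, a computation is protected by \emph{layers} that are peeled one after another, and the cost of a requirement is the number of permissions that its enumerations consume. For the lattices studied there, this cost is bounded by an ordinal below $\omega^\omega$. Here we arrange layers so that peeling them forever would compute the halting problem from an incomplete set. The cost is then finite, although no ordinal bound is supplied in advance, and a non-low$_2$ degree can pay it.

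Section~\ref{sec:sufficient} obtains a small pair from a low$_2$ degree by combining known theorems. Section~\ref{sec:necessary} contains the layering construction and the converse. In Section~\ref{sec:reject} we check that no clause of the definition can be dropped, and in Section~\ref{sec:topped} we draw two consequences. Section~\ref{sec:future} lists some questions.

\subsection{Fickleness and $M_3$} \label{sec:fickle}
We need only one level of the fickleness hierarchy. Ordinals below $\omega^2$ are represented by their Cantor normal forms.

\begin{Definition}[\citealp{dg2020}]
    A function $f$ is \emph{$\omega^2$-computably approximable} ($\omega^2$-c.a.) if there are computable functions $f(x,s)$ and $m(x,s)<\omega^2$ such that $f(x)=\lim_sf(x,s)$ and $m(x,s+1)\leq m(x,s)$, where the inequality is strict whenever $f(x,s+1)\neq f(x,s)$. A degree is \emph{totally $\omega^2$-c.a.} if every function that it computes is $\omega^2$-c.a.
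\end{Definition}

The $M_3$-free degrees lie between this level and low$_2$:

\begin{Theorem} \label{thm:m3}
    Let $\bm{z}\in\Rt$.
    \begin{enumerate}
        \item[(a)] \citep{dg2020} If $\bm{z}$ is totally $\omega^2$-c.a., then $\bm{z}$ is $M_3$-free.
        \item[(b)] \citep{ds1996} If $\bm{z}$ is $M_3$-free, then $\bm{z}$ is low$_2$.
    \end{enumerate}
\end{Theorem}

Part (a) is a special case of the theorem that a degree bounds $M_3$ exactly when it computes a function that is $\omega^n$-c.a.\ for no $n$. We use nothing else about $M_3$. In particular, it may be replaced throughout by any of the three other lattices shown by \citet{ko2021} to be bounded by the same degrees.

A \emph{splitting} $B=Z_0\sqcup Z_1$ is a partition of $B$ into two r.e.\ sets. Recall that then $B\equiv_\turing Z_0\oplus Z_1$. The halves can always be kept at the level above:

\begin{Theorem}[\citealp{admn2023}] \label{thm:split}
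    Every r.e.\ set has a splitting into two sets of totally $\omega^2$-c.a.\ degree.
\end{Theorem}

\subsection{Some ``Listable'' Families of Sets} \label{sec:listable}
Call a family of r.e.\ sets \emph{listable} if it consists of the members of a uniformly r.e.\ sequence. We write $W_e$ for the $e$-th r.e.\ set and $K$ for the halting set. The following lemma is classical, and we include its short proof.

\begin{Lemma}[\citealp{yates1969}] \label{lemma:list}
    \begin{enumerate}
        \item[(a)] If a family $\mathcal{S}$ of r.e.\ sets contains the finite sets and $\{e:W_e\in\mathcal{S}\}$ is $\Sigma^0_3$, then $\mathcal{S}$ is listable.
        \item[(b)] If $Z$ is low$_2$, then $\{e:W_e\leqt Z\}$ is $\Sigma^0_3$. Hence the r.e.\ sets computable from $Z$ are listable.
    \end{enumerate}
\end{Lemma}
\begin{proof}
    (a) Choose a computable $P$ such that $W_e\in\mathcal{S}$ if and only if $(\exists d)(\forall x)(\exists y)\,P(e,d,x,y)$. Enumerate $W_{e,s}$ into $S_{\langle e,d\rangle}$ once we see that $(\forall x\leq s)(\exists y)\,P(e,d,x,y)$. If $d$ is a witness for $e$, then $S_{\langle e,d\rangle}=W_e$. Otherwise $S_{\langle e,d\rangle}$ is finite.

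    (b) The index set is $\Sigma^0_3$ relative to $Z$, so it is r.e.\ in $Z''\equiv_\turing\emptyset''$.
\end{proof}

To bound a listable family while avoiding a cone, we use the strong form of Shoenfield's Thickness Lemma. Write $B^{[e]}=\{x:\langle x,e\rangle\in B\}$.

\begin{Theorem}[{\citealp[Section~VIII.2]{soare1987}}] \label{thm:thick}
    Let $\langle S_e\rangle_{e\in\omega}$ be uniformly r.e., and let $C$ be an r.e.\ set with $C\nleqt S_0\oplus\cdots\oplus S_e$ for all $e$. There is an r.e.\ set $B$ such that $C\nleqt B$, and $B^{[e]}$ differs finitely from $S_e$ for all $e$.
\end{Theorem}

Finally, we need the relativized form of Martin's domination theorem.

\begin{Theorem}[\citealp{martin1966}] \label{thm:martin}
    If $A$ is r.e.\ and not low$_2$, then for every total $h\leqt\emptyset'$ there is a total $g\leqt A$ with $g(j)>h(j)$ for infinitely many $j$.
\end{Theorem}

\section{Low$_2$-ness is Sufficient for Distributing} \label{sec:sufficient}
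We prove that (1) implies (2) in Theorem~\ref{thm:main}. The pair can even avoid any cone that $\bm{a}$ avoids.

\begin{Theorem} \label{thm:sufficient}
    Let $\bm{a}$ be low$_2$ and let $\bm{c}\nleq\bm{a}$. There are $M_3$-free degrees $\bm{z}_0,\bm{z}_1$ with $\bm{c}\nleq\bm{z}_0\cup\bm{z}_1$ such that every $\bm{y}\leq\bm{a}$ distributes over $(\bm{z}_0,\bm{z}_1)$.
\end{Theorem}

Since $\bm{0}'$ is not low$_2$, we may take $\bm{c}=\bm{0}'$, and then the pair is small. The proof stores all r.e.\ sets below $\bm{a}$ in the columns of one set, which is a weak form of the topped degrees of \citet{ds1995}. A single splitting of that set then splits every column.

\begin{proof}
    Fix r.e.\ sets $A\in\bm{a}$ and $C\in\bm{c}$. By Lemma~\ref{lemma:list}, let $\langle S_e\rangle_e$ list the r.e.\ sets computable from $A$. Their finite joins are computable from $A$, and so do not compute $C$. Let $B$ be given by Theorem~\ref{thm:thick}, and let $B=Z_0\sqcup Z_1$ be given by Theorem~\ref{thm:split}. The degrees $\bm{z}_i=\deg Z_i$ are $M_3$-free by Theorem~\ref{thm:m3}(a), and $\bm{c}\nleq\deg B=\bm{z}_0\cup\bm{z}_1$.

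    Given $\bm{y}\leq\bm{a}$, choose $e$ with $S_e\in\bm{y}$. Then $B^{[e]}\in\bm{y}$, and
    \[B^{[e]}=Z_0^{[e]}\sqcup Z_1^{[e]}\]
    is a splitting with $Z_i^{[e]}\leqt Z_i$. The degrees of its halves show that $\bm{y}$ distributes.
\end{proof}

\section{Low$_2$-ness is Necessary for Distributing} \label{sec:necessary}
The degrees that distribute over a small pair are represented by a listable family of incomplete sets. We show that such a family cannot keep up with a non-low$_2$ degree.

\begin{Theorem} \label{thm:escape}
    Let $\langle X_c\rangle_{c\in\omega}$ be uniformly r.e., with $K\nleqt X_c$ for all $c$. If $A$ is r.e.\ and not low$_2$, there is a low r.e.\ set $Y\leqt A$ such that $Y\not\equiv_\turing X_c$ for all $c$.
\end{Theorem}

For $A=K$, the existence of a degree missed by the sequence goes back to \citet{yates1966,yates1969}. The closest predecessor known to us is the theorem of \citet{downey1997} that an incomplete r.e.\ set $A$ is low$_2$ if every degree below it contains half of a splitting of $A$. That is the case where the family consists of those halves and the finite sets. We need families that are not tied to $A$, since the members of a small pair need not be comparable with $\bm{a}$.

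\begin{Corollary} \label{cor:necessary}
    Let $\bm{a}$ be non-low$_2$ and let $(\bm{z}_0,\bm{z}_1)$ be a small pair. Then some low $\bm{y}\leq\bm{a}$ is not the least upper bound of
    \[I=\{\bm{u}\leq\bm{y}:\bm{u}\leq\bm{z}_0\text{ or }\bm{u}\leq\bm{z}_1\}.\]
\end{Corollary}
\begin{proof}
    Fix r.e.\ sets $A\in\bm{a}$ and $Z_i\in\bm{z}_i$. By Theorem~\ref{thm:m3}(b), both $Z_i$ are low$_2$. Let $\langle U_p\rangle_p$ and $\langle V_q\rangle_q$ list the r.e.\ sets computable from $Z_0$ and from $Z_1$ respectively, and let $X_{\langle p,q\rangle}=U_p\oplus V_q$. These sets are computable from $Z_0\oplus Z_1$, so they are incomplete. Their degrees are exactly those that distribute over $(\bm{z}_0,\bm{z}_1)$. By Theorem~\ref{thm:escape}, there is a low r.e.\ set $Y\leqt A$ whose degree $\bm{y}$ does not distribute.

    Since $Y$, $Z_0$ and $Z_1$ are all low$_2$, Lemma~\ref{lemma:list}(b) shows that $\{e:\deg W_e\in I\}$ is $\Sigma^0_3$. So the r.e.\ sets with degree in $I$ have a listing $\langle S_e\rangle_e$. Any finite join of members of $I$ lies below $\bm{y}$ and distributes over the pair, so it is strictly below $\bm{y}$. Theorem~\ref{thm:thick}, with $C=Y$, now gives an upper bound of $I$ that is not above $\bm{y}$.
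\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    Theorem~\ref{thm:sufficient} shows that (1) implies (2). If $\bm{y}=\bm{y}_0\cup\bm{y}_1$ with $\bm{y}_i\leq\bm{z}_i$, then both $\bm{y}_i$ belong to the set in (3), so (2) implies (3). Corollary~\ref{cor:necessary} shows that (3) implies (1). Finally, (1) implies (4) by Lemma~\ref{lemma:list}(b), and (4) implies (1) by Theorem~\ref{thm:escape}.
\end{proof}

It remains to prove Theorem~\ref{thm:escape}. Fix computable enumerations of $A$, $K$, and the sets $X_c$, and let $\langle\Phi_e\rangle_e$ list the Turing functionals. The suffix $[s]$ means that a computation is run for $s$ steps on the stage $s$ approximation of its oracle. A computation with \emph{use} $u$ queries only numbers below $u$, and $u$ is least with this property. Uses at stage $s$ are at most $s$. The approximation $Y_s$ consists of the numbers enumerated before stage $s$.

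Index the triples $(X,\Gamma,\Xi)$, where $X$ is one of the $X_c$ and $\Gamma,\Xi$ are functionals, computably by $i\in\omega$. We meet the requirements
\begin{align*}
    R_i:&\;\;\Gamma(X)\neq Y\ \text{ or }\ \Xi(Y)\neq X,\\
    N_i:&\;\;\Phi_i(Y;i)[s]\downarrow\text{ for infinitely many }s\implies\Phi_i(Y;i)\downarrow.
\end{align*}

Consider $R_i$. We pick a follower $n$ and wait for a stage $t$ at which $\Gamma(X;n)=0$ with use at most $u$, and $\Xi(Y)\rest u=X\rest u$. We call $(n,u,t)$ a \emph{layer}. While we keep small numbers out of $Y$, the set $X$ cannot change below $u$ without losing. Once we enumerate $n$, it must change below $u$ to avoid losing. So we decide whether $X\rest u$ changes.

One layer is not enough, since $X$ can afford one change. We therefore build a stack of layers, each follower being picked after the previous layer is in place (Figure~\ref{fig:layers}). Peeling an outer layer then leaves the inner ones protected, as with the confirmed followers of \citet{ls1975}. We peel the $k$-th layer only if $k$ enters $K$, in the manner of the coding strategy of \citet{sacks1964}. If $X$ answered every peel forever, it would compute $K$.

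\begin{figure}[tpb]
    \centering
    \begin{tikzpicture}[thick]
        \draw[->] (-0.5,0)--(10,0) node[right] {$Y$};
        \foreach \k in {0,1,2} {
            \draw (3.2*\k,0.12)--(3.2*\k,-0.12) node[below] {$n_{\k}$};
            \draw (3.2*\k+2.3,0.12)--(3.2*\k+2.3,-0.12) node[below] {$t_{\k}$};
            \draw (3.2*\k,0.3) rectangle (3.2*\k+2.3,1.0);
            \node at (3.2*\k+1.15,0.65) {codes $K(\k)$};
        }
    \end{tikzpicture}
    \caption{A stack of layers. The initial segment $Y\rest t_k$ holds $X\rest u_k$ in place. Enumerating $n_k$ costs one permission, forces a change in $X\rest u_k$, and leaves the layers to its left intact.}
    \label{fig:layers}
\end{figure}

Each peel needs a permission from $A$. We give $R_i$ infinitely many \emph{agents} $\rho_{i,j}$, where $\rho_{i,j}$ draws all its permissions from the \emph{code} $j$. We want to bound the time of the last request of $\rho_{i,j}$ by some $h(j)$ with $h\leqt\emptyset'$, and to take permissions from a function $g\leqt A$ that escapes $h$. But the requests depend on $g$, while $g$ must be chosen after $h$. We avoid this circle by running one construction for each possible index $e$ of $g$, and letting $h$ account for all of them. This use of domination is adapted from the non-low$_2$ permitting of \citet{ds1996}.

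\begin{Definition} \label{def:permit}
    We say that \emph{$e$ permits $j$ at stage $s$} unless $\Phi_e(A;j)[s]$ converges, with a value less than $s$, and with a use $u$ such that $A_s\rest u=A_{s-1}\rest u$. Here $A_{-1}=\emptyset$.
\end{Definition}

This relation is computable in $e$, $j$ and $s$, whether or not $\Phi_e(A)$ is total.

\begin{Lemma} \label{lemma:permit}
    Suppose that $g=\Phi_e(A)$ is total.
    \begin{enumerate}
        \item[(a)] There is a function $d\leqt A$ such that $e$ permits $j$ at no stage $s\geq d(j)$.
        \item[(b)] For every $j$, there is a stage $s\geq g(j)$ at which $e$ permits $j$.
    \end{enumerate}
\end{Lemma}
\begin{proof}
    (a) Using $A$, find a stage $t$ at which $\Phi_e(A;j)[t]$ converges with $A_t$ correct below the use. Let $d(j)=\max\{t,g(j)\}+1$.

    (b) Suppose not. At stage $g(j)$ there is then a convergent computation, say with use $u$, whose value is less than $g(j)$. This computation is false. Let $t>g(j)$ be the first later stage at which $A$ changes below $u$. Since $e$ does not permit $j$ at $t$, the computation $\Phi_e(A;j)[t]$ converges with a use $u'$ such that $A_t\rest u'=A_{t-1}\rest u'$. Both computations are valid for the oracle $A_{t-1}$, so they coincide and $u'=u$. This contradicts the choice of $t$.
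\end{proof}

We now describe the construction with index $e$. An agent keeps a finite stack of layers, whose \emph{positions} are numbered $0,1,\ldots$ from the bottom. At stage $s$, a layer $(n,u,t)$ in position $k$ is
\begin{itemize}
    \item \emph{broken} if $X_s\rest u\neq X_t\rest u$, and
    \item \emph{stale} if $k\in K_s\setminus K_t$.
\end{itemize}
Since $X$ and $K$ are r.e., a broken or stale layer stays so for as long as it is in the stack.

The agent is always in one of the phases below, unless it has \emph{halted}. It is \emph{ready} at stage $s$ if its phase involves no waiting, or if the condition it waits for holds at $s$. A halted agent is not ready. To \emph{act} is to carry out one phase.

\begin{framed}
    \noindent\textbf{$\rho_{i,j}$-strategy}: Let $(X,\Gamma,\Xi)$ be the $i$-th triple. To \emph{initialize} the agent, discard its follower and its stack, and put it in phase 1.
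    \begin{enumerate}
        \item \emph{Appoint}: Pick a follower $n$ larger than the current stage and all earlier followers. Go to phase 2.

        \item \emph{Seal}: Wait for a stage $s$ such that $\Gamma(X;n)[s]\downarrow=0$ and $\Xi(Y)[s]\rest u=X_s\rest u$, where $u$ is the maximum of the use of $\Gamma(X;n)[s]$ and the second entries of the layers in the stack. Put $(n,u,s)$ on top of the stack. Go to phase 3.

        \item \emph{Inspect}: If some layer is broken, halt. Otherwise, if no layer is stale, go to phase 1. Otherwise, let the \emph{target} $k$ be the least position of a stale layer, and go to phase 4.

        \item \emph{Peel}: Wait for a stage at which $e$ permits $j$. If some layer is broken at that stage, halt. Otherwise, let $(n,u,t)$ be the layer in position $k$. Enumerate $n$ into $Y$, remove all layers in positions $\geq k$, and go to phase 5.

        \item \emph{Confirm}: With $u$ and $t$ as in the last peel, wait for a stage $s$ such that $X_s\rest u\neq X_t\rest u$. Go to phase 1.
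    \end{enumerate}
\end{framed}

\begin{framed}
    \noindent\textbf{$N_i$-strategy}: The strategy is \emph{ready} at stage $s$ if $\Phi_i(Y;i)[s]\downarrow$ and it has not acted since it was last initialized. It enumerates nothing when it acts.
\end{framed}

Arrange all strategies $\rho_{i,j}$ and $N_i$ in a computable priority list of order type $\omega$.

\begin{framed}
    \noindent\textbf{Construction $e$.} \emph{Stage $0$}: Every strategy is initialized.

    \emph{Stage $s>0$}: If one of the first $s$ strategies is ready, the one of highest priority acts, and all strategies of lower priority than it are initialized.
\end{framed}

The constructions are computable uniformly in $e$. The central point is that an agent makes finitely many requests however generously it is permitted. So the next lemma makes no assumption on $\Phi_e(A)$.

\begin{Lemma} \label{lemma:finite}
    For every $e$, every strategy acts finitely often in construction $e$.
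\end{Lemma}
\begin{proof}
    We use induction on priority, and work after the last initialization of the strategy. An $N_i$-strategy then acts at most once. Suppose that an agent acts infinitely often. Then it never halts, and it completes every phase that it enters. In particular it seals and inspects infinitely often. Call a layer \emph{permanent} if it is never removed.

    Claim 1: Every position eventually holds a permanent layer. When $k$ is the target of a peel, $k$ is already in $K$, so layers put in position $k$ afterwards are never stale. Thus each position is the target of at most one peel. After the last peel with target $\leq k$, no layer in a position $\leq k$ is removed. The agent keeps adding layers, so position $k$ is eventually filled for good.

    Claim 2: If $(n,u,t)$ is permanent and in position $k$, then $X_t\rest u=X\rest u$ and $K_t(k)=K(k)$. If the first equation failed, a later inspection would find a broken layer and the agent would halt. If the second failed, a later inspection would choose a target $\leq k$, and the next peel would remove the layer.

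    Claim 3: If $(n,u,t)$ is not permanent, then $X_t\rest u\neq X\rest u$. Suppose that it is removed at stage $s$, by a peel whose target holds $(n',u',t')$. The target is not above our layer, so $u'\leq u$ by the choice of $u$ in phase 2. No layer is broken at stage $s$, so
    \[X_t\rest u'=X_s\rest u'=X_{t'}\rest u'.\]
    The agent goes on to complete phase 5, so $X\rest u'\neq X_{t'}\rest u'$. Hence $X\rest u\neq X_t\rest u$.

    We can now compute $K$ from $X$. Given $k$, run the construction until the agent puts in position $k$ a layer $(n,u,t)$ with $X_t\rest u=X\rest u$. Such a layer appears by Claims 1 and 2, and it is permanent by Claim 3. By Claim 2, $K(k)=K_t(k)$. This contradicts $K\nleqt X$.
\end{proof}

Every agent acts at least once, since phase 1 involves no waiting. Let $r(e,i,j)$ be the last stage of construction $e$ at which $\rho_{i,j}$ or a strategy of higher priority acts. By Lemma~\ref{lemma:finite} the function $r$ is total. It is computable from $\emptyset'$, which can decide whether such an action occurs after a given stage. Therefore
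\[h(j)=\max\{r(e,i,j):e,i\leq j\}\]
is computable from $\emptyset'$. By Theorem~\ref{thm:martin}, we can fix $e$ such that $g=\Phi_e(A)$ is total and $g(j)>h(j)$ for infinitely many $j$. Let $Y$ be the set enumerated by construction $e$.

\begin{Lemma} \label{lemma:below}
    $Y\leqt A$, and $Y$ is low.
\end{Lemma}
\begin{proof}
    If $n$ has not been appointed by stage $n$, then $n\notin Y$. Otherwise $n$ belongs to a unique agent $\rho_{i,j}$, and can be enumerated only at a stage at which $e$ permits $j$. So $n\in Y$ if and only if $n\in Y_{d(j)}$, where $d\leqt A$ is given by Lemma~\ref{lemma:permit}(a).

    Suppose that $\Phi_i(Y;i)[s]\downarrow$ for infinitely many $s$. Then the $N_i$-strategy acts at some stage $s$ after its last initialization. Strategies of higher priority never act again, and those of lower priority have only followers greater than $s$ from then on. So the computation is preserved, and $N_i$ is met. Thus $Y'(i)$ is the limit of the computable guesses whether $\Phi_i(Y;i)[s]\downarrow$, and $Y'\leqt\emptyset'$.
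\end{proof}

\begin{Lemma} \label{lemma:met}
    Every requirement $R_i$ is met.
\end{Lemma}
\begin{proof}
    Choose $j\geq e,i$ with $g(j)>h(j)$, and let $\rho=\rho_{i,j}$ and $r=r(e,i,j)$. Then $r<g(j)$. After stage $r$, the agent $\rho$ is never initialized. It is also never ready, since otherwise it or a strategy of higher priority would act. So its final phase is not 1 or 3. Nor is it 4, because $e$ permits $j$ at some stage $\geq g(j)$ by Lemma~\ref{lemma:permit}(b). Three cases remain.

    Case 1 --- $\rho$ stays in phase 2. Its current follower $n$ never enters $Y$. If $\Gamma(X)=Y$ and $\Xi(Y)=X$, then the condition of phase 2 would hold at all sufficiently large stages, and $\rho$ would be ready. So one of the two equations fails.

    Case 2 --- $\rho$ stays in phase 5. Let $(n,u,t)$ be the target layer of its last peel. Then $n\in Y$ and $X\rest u=X_t\rest u$. The computation $\Gamma(X;n)[t]=0$ has use at most $u$, so it is correct. Thus $\Gamma(X;n)\neq Y(n)$.

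    Case 3 --- $\rho$ has halted. Its final stack contains a broken layer $(n,u,t)$. We check that no number below $t$ enters $Y$ at or after stage $t$. No strategy of higher priority acts after stage $t$, or the stack would have been discarded. Strategies of lower priority were initialized at stage $t$, so their later followers exceed $t$. Any peel by $\rho$ after stage $t$ had its target above our layer, since the layer was not removed. The follower enumerated by such a peel was appointed after stage $t$, and so exceeds $t$. Hence the $\Xi$-computations seen at stage $t$ are preserved, and
    \[\Xi(Y)\rest u=X_t\rest u\neq X\rest u.\qedhere\]
\end{proof}

Lemmas~\ref{lemma:below} and \ref{lemma:met} complete the proof of Theorem~\ref{thm:escape}.

\section{Rejecting some ``Shorter'' Definitions} \label{sec:reject}
Condition (2) of Theorem~\ref{thm:main} has three ingredients: the join is incomplete, the pair is $M_3$-free, and one pair serves all $\bm{y}\leq\bm{a}$. Incomplete non-low$_2$ degrees exist, so the next lemma shows that each ingredient is needed.

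\begin{Lemma} \label{lemma:reject}
    Let $\bm{a}$ be any incomplete degree.
    \begin{enumerate}
        \item[(a)] There is a pair of $M_3$-free degrees over which every degree distributes.
        \item[(b)] There is a pair with incomplete join over which every $\bm{y}\leq\bm{a}$ distributes.
        \item[(c)] Every $\bm{y}\leq\bm{a}$ distributes over some small pair.
    \end{enumerate}
\end{Lemma}
\begin{proof}
    (a) By Theorems~\ref{thm:split} and \ref{thm:m3}(a), there is a splitting $K=Z_0\sqcup Z_1$ into sets of $M_3$-free degree. Every r.e.\ set is $f^{-1}(K)$ for some computable $f$. It splits as $f^{-1}(Z_0)\sqcup f^{-1}(Z_1)$, and $f^{-1}(Z_i)\leqt Z_i$.

    (b) Take the pair $(\bm{a},\bm{a})$.

    (c) Apply Theorems~\ref{thm:split} and \ref{thm:m3}(a) to an r.e.\ set in $\bm{y}$.
\end{proof}

\section{Some ``Topped'' Degrees} \label{sec:topped}
A degree is \emph{$m$-topped} if it contains an r.e.\ set $B$ to which all r.e.\ sets $Y\leqt B$ are many-one reducible. Such a degree is low$_2$ or complete \citep{dj1987}. Applying the proof of Lemma~\ref{lemma:reject}(a) to $B$ shows that every $m$-topped degree satisfies the hypothesis of the next corollary. So this dichotomy has a purely order-theoretic form.

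\begin{Corollary}
    Suppose that $\bm{b}=\bm{z}_0\cup\bm{z}_1$, where $\bm{z}_0$ and $\bm{z}_1$ are $M_3$-free, and that every $\bm{y}\leq\bm{b}$ distributes over $(\bm{z}_0,\bm{z}_1)$. Then $\bm{b}$ is low$_2$ or complete.
\end{Corollary}
\begin{proof}
    If $\bm{b}$ is incomplete, the pair is small and Theorem~\ref{thm:main} applies.
\end{proof}

The same dichotomy describes the principal ideals that can be listed up to degree. Listable families of degrees also arise in the study of r.e.\ members of $\Pi^0_1$ classes \citep{cdn2024}.

\begin{Corollary}
    The degrees below $\bm{a}$ are exactly the degrees of the members of some listable family if and only if $\bm{a}$ is low$_2$ or complete.
\end{Corollary}
\begin{proof}
    If $\bm{a}$ is low$_2$, use Lemma~\ref{lemma:list}, and if it is complete, use all r.e.\ sets. Conversely, if $\bm{a}$ is incomplete, then so are the members of the family, and condition (4) of Theorem~\ref{thm:main} holds.
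\end{proof}

\section{Future Work} \label{sec:future}
Our argument answers Shore's question for low$_2$ only. It rests on Lemma~\ref{lemma:list} and Theorem~\ref{thm:martin}, both of which are specific to that class.

\begin{Question}
    Is there a natural definition of the high degrees, or of the low$_3$ degrees, in $\Rt$?
\end{Question}

One may also try a more restrictive test for the pair. The degrees that bound no critical triple are the totally $\omega$-c.a.\ ones, but Theorem~\ref{thm:split} fails at that level \citep{dn2018}.

\begin{Question}
    Which degrees satisfy condition (2) of Theorem~\ref{thm:main} if $\bm{z}_0$ and $\bm{z}_1$ must be totally $\omega$-c.a.?
\end{Question}

Finally, we do not know whether Corollary~\ref{cor:sigma3} is optimal.

\begin{Question}
    Are the low$_2$ degrees definable in $\langle\Rt,\leqt\rangle$ by a $\Sigma_2$ or a $\Pi_2$ formula?
\end{Question}

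\begin{thebibliography}{99}

\bibitem[Ambos-Spies et~al.(2023)]{admn2023}
Ambos-Spies, K., Downey, R.G., Monath, M., Ng, K.M., 2023. Notes on Sacks' splitting theorem. Journal of Symbolic Logic, doi:10.1017/jsl.2023.77.

\bibitem[Csima et~al.(2024)]{cdn2024}
Csima, B.F., Downey, R., Ng, K.M., 2024. On the c.e.\ degrees realizable in $\Pi^0_1$ classes. Journal of Symbolic Logic.

\bibitem[Downey(1997)]{downey1997}
Downey, R., 1997. On the universal splitting property. Mathematical Logic Quarterly 43, 311--320.

\bibitem[Downey and Greenberg(2020)]{dg2020}
Downey, R., Greenberg, N., 2020. A Hierarchy of Turing Degrees. Annals of Mathematics Studies 206, Princeton University Press.

\bibitem[Downey et~al.(2007)]{dgw2007}
Downey, R., Greenberg, N., Weber, R., 2007. Totally $\omega$-computably enumerable degrees and bounding critical triples. Journal of Mathematical Logic 7, 145--171.

\bibitem[Downey and Jockusch(1987)]{dj1987}
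Downey, R.G., Jockusch, C.G., 1987. T-degrees, jump classes, and strong reducibilities. Transactions of the American Mathematical Society 301, 103--136.

\bibitem[Downey and Lempp(1997)]{dl1997}
Downey, R.G., Lempp, S., 1997. Contiguity and distributivity in the enumerable Turing degrees. Journal of Symbolic Logic 62, 1215--1240.

\bibitem[Downey and Ng(2018)]{dn2018}
Downey, R., Ng, K.M., 2018. Splitting into degrees with low computational strength. Annals of Pure and Applied Logic 169, 803--834.

\bibitem[Downey and Shore(1995)]{ds1995}
Downey, R., Shore, R.A., 1995. Degree theoretic definitions of the low$_2$ recursively enumerable sets. Journal of Symbolic Logic 60, 727--756.

\bibitem[Downey and Shore(1996)]{ds1996}
Downey, R., Shore, R.A., 1996. Lattice embeddings below a nonlow$_2$ recursively enumerable degree. Israel Journal of Mathematics 94, 221--246.

\bibitem[Ko(2019)]{ko2019}
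Ko, L., 2019. Nonlowness independent from frequent mind changes. arXiv:1906.06381.

\bibitem[Ko(2021)]{ko2021}
Ko, L., 2021. Towards characterizing the $>\omega^2$-fickle recursively enumerable Turing degrees. arXiv:2109.09215.

\bibitem[Ladner and Sasso(1975)]{ls1975}
Ladner, R.E., Sasso, L.P., 1975. The weak truth table degrees of recursively enumerable sets. Annals of Mathematical Logic 8, 429--448.

\bibitem[Leonhardi(1996)]{leonhardi1996}
Leonhardi, S.D., 1996. Nonbounding and Slaman triples. Annals of Pure and Applied Logic 79, 139--163.

\bibitem[Martin(1966)]{martin1966}
Martin, D.A., 1966. Classes of recursively enumerable sets and degrees of unsolvability. Zeitschrift f\"ur Mathematische Logik und Grundlagen der Mathematik 12, 295--310.

\bibitem[Nies et~al.(1998)]{nss1998}
Nies, A., Shore, R.A., Slaman, T.A., 1998. Interpretability and definability in the recursively enumerable degrees. Proceedings of the London Mathematical Society 77, 241--291.

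\bibitem[Sacks(1964)]{sacks1964}
Sacks, G.E., 1964. The recursively enumerable degrees are dense. Annals of Mathematics 80, 300--312.

\bibitem[Shore(2000)]{shore2000}
Shore, R.A., 2000. Natural definability in degree structures, in: Computability Theory and Its Applications. Contemporary Mathematics 257, American Mathematical Society, pp.~255--271.

\bibitem[Shore and Slaman(1990)]{ss1990}
Shore, R.A., Slaman, T.A., 1990. Working below a low$_2$ recursively enumerable degree. Archive for Mathematical Logic 29, 201--211.

\bibitem[Shore and Slaman(1993)]{ss1993}
Shore, R.A., Slaman, T.A., 1993. Working below a high recursively enumerable degree. Journal of Symbolic Logic 58, 824--859.

\bibitem[Soare(1987)]{soare1987}
Soare, R.I., 1987. Recursively Enumerable Sets and Degrees. Springer.

\bibitem[Yates(1966)]{yates1966}
Yates, C.E.M., 1966. On the degrees of index sets. Transactions of the American Mathematical Society 121, 309--328.

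\bibitem[Yates(1969)]{yates1969}
Yates, C.E.M., 1969. On the degrees of index sets.\ II. Transactions of the American Mathematical Society 135, 249--266.

\end{thebibliography}

\end{document}
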